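\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\newtheorem{definition}[thm]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\FI}{\mathrm{FI}}
\newcommand{\VI}{\mathrm{VI}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
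\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Kdim}{Kdim}

\begin{document}

\title{Categories of FI type in every characteristic: classification, character polynomials and the Krull filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gadish introduced categories of $\FI$ type and showed that the characters of their free modules over $\mathbb C$ are character polynomials. We describe the eventual behavior of all finitely generated modules, over all fields. This includes the defining characteristic, which earlier structure theorems exclude even for the category $\VI$ of finite vector spaces. For instance, the dimension of a finitely generated $\VI_q$-module over any field is eventually a polynomial in $n$ and $q^n$.

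Along the way we classify the categories of $\FI$ type up to a finite group action, and determine exactly which of them have the Noetherian property, over any Noetherian ring. The same method determines the Krull filtration of the category of generic representations of a finite field. This proves Djament's extremely strong artinian conjecture, and with it Powell's strong artinian conjecture.
\end{abstract}

\section{Introduction}
This paper determines how much representation stability follows from the axioms of a category of $\FI$ type \cite{Ga}. We show that the axioms allow only two families of building blocks. We then enlarge the class of free modules slightly, and show that every finitely generated module is built from the enlarged class, whatever the characteristic.

\subsection{Motivation}
A \emph{$\CC$-module} over a ring $k$ is a functor $d\mapsto M_d$ from a category $\CC$ to $k$-modules. It contains a representation of each group $G_d=\Aut(d)$. Church--Ellenberg--Farb \cite{CEF} proved that for $\CC=\FI$, in characteristic zero, a single polynomial in the cycle counts eventually gives all the characters of a finitely generated module. Gadish proposed the following setting for such results. Write $c\le d$ if $\Hom(c,d)\neq\varnothing$.

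\begin{definition}[\textbf{Categories of $\FI$ type} \cite{Ga}]
An essentially small category is \emph{of $\FI$ type} if:
\begin{enumerate}
\item its hom-sets are finite;
\item morphisms are monic and endomorphisms are invertible;
\item $G_d$ is transitive on $\Hom(c,d)$ whenever $c\le d$;
\item each $d$ has only finitely many isomorphism classes $c\le d$;
\item pullbacks exist, and each diagram $c_1\leftarrow c_0\to c_2$ has a \emph{weak push-out} $c_1\amalg_{c_0}c_2$, that is, an initial completion to a pullback square.
\end{enumerate}
\end{definition}

We always assume that $\CC$ is connected, since components can be treated separately. ``For large $d$'' means for all $d$ above some fixed object.

The free modules of \cite{Ga} are the finite sums of modules $\Ind_c(\theta)=k[\Hom(c,-)]\otimes_{G_c}\theta$. Over $\mathbb C$ their characters are \emph{character polynomials}. These are the linear combinations of the functions $\binom X\mu$, where $\mu\subset G_c$ is a conjugacy class and $\binom X\mu(g)$ counts the $g$-stable subobjects isomorphic to $c$ on which $g$ has class $\mu$. For general finitely generated modules, \cite{Ga} obtains stabilization of coinvariants but no character formula.

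\begin{question}
What are the eventual dimensions and characters of an arbitrary finitely generated module over a category of $\FI$ type, with coefficients in an arbitrary field?
\end{question}

\subsection{Results for individual categories}
The closest earlier results are the following.
\begin{enumerate}
\item For $\FI$ in positive characteristic the question is answered by Church--Ellenberg--Farb--Nagpal \cite{CEFN}, Nagpal \cite{Na1} and Harman \cite{Ha}. Li--Yu \cite{LY} treat $\FI^m$.
\item For the category $\VI_q$ of finite $\F_q$-vector spaces and injections, Gan--Watterlond \cite{GW} treat characteristic zero. Nagpal \cite{Na2} proved a shift theorem whenever $q$ is invertible in $k$, and deduced that dimensions are eventually polynomial in $q^n$. See Gan--Ta \cite{GT} for $\VI^m$.
\item Putman--Sam \cite{PS} and Sam--Snowden \cite{SS} proved the Noetherian property for $\VI_q$ over every Noetherian ring.
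\end{enumerate}
Both of Nagpal's statements fail when $\operatorname{char}k$ divides $q$, as he shows with the module $V\mapsto V$. He also points out that this case is tied to the open strong artinian conjecture. To our knowledge no structure theorem was available there.

\subsection{Classification and twisted free modules}
\begin{example}[\textbf{The building blocks}]
For a finite group $G$, let $\FI_G$ be the category of finite free $G$-sets and equivariant injections. We say that it has \emph{set type}.

Let $D,E$ be $\F_q$-vector spaces with $D$ finite. An object of $\VI_q(D,E)$ is a finite vector space $V$ together with linear maps $D\hookrightarrow V\xrightarrow{\phi}E$ whose composite is zero. Morphisms are the linear injections that commute with both maps. We say that this category has \emph{linear type}.
\end{example}

A category $\CC$ of $\FI$ type has a least object $0$. It is the quotient of the undercategory $\CC^\circ=0/\CC$ by a free action of the finite group $G_0$. In particular $\CC=\CC^\circ$ when $\CC$ has an initial object.

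\begin{thmx}[\textbf{Classification}]\label{A}
If $\CC$ is of $\FI$ type, then $\CC^\circ$ is equivalent to a restricted product $\prod'_i\CC_i$ of categories of the forms $\FI_{G}$ and $\VI_{q}(D,E)$. Conversely, every such product is of $\FI$ type.
\end{thmx}

Here ``restricted'' means that almost all components $d_i$ of an object $d$ are initial. An \emph{atom} is an object with exactly two subobjects. Up to isomorphism, $\CC$ has finitely many atoms exactly when there are finitely many factors and every $E$ is finite.

A free module of degree $c$ is a direct sum indexed by the subobjects $w\cong c$ of $d$, and automorphisms fixing $w$ pointwise act trivially on the summand of $w$. In a \emph{twisted free} module (Definition \ref{def:tw}) the summand may also depend polynomially on the vector spaces that make up $d$. An example over $k=\F_q$ is the $\VI_q$-module $V\mapsto\bigoplus_{\dim W=2}\Lambda^3(V/W)$.

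A class of modules has the \emph{two-out-of-three property} if it contains the third term of any short exact sequence of which it contains two terms.

\begin{thmx}[\textbf{Twisted free modules generate}]\label{B}
Let $\CC$ be of $\FI$ type with finitely many atoms, and let $k$ be any field. Suppose a class with the two-out-of-three property contains the twisted free modules, and the finitely generated modules that vanish for large $d$. Then it contains every finitely generated module.
\end{thmx}

For a factor of set type, let $n_i(d)$ be the number of orbits in $d_i$. For a factor $\VI_{q_i}(D_i,E_i)$, let $n_i(d)$ be the dimension of $H_i(d)=\ker\phi/D_i$. If $p=\operatorname{char}k$ divides $q_i$, let $\tau_{i,j}(g)$ be the Brauer character of $g^j$ on $H_i(d)$. Let $\chi_M$ be the character of $M$ if $p=0$, and its Brauer character on $p$-regular elements if $p>0$. Our main result is the following. It needs no assumption on atoms.

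\begin{thmx}[\textbf{Character polynomials in every characteristic}]\label{C}
Let $\CC$ be any category of $\FI$ type, and $M$ a finitely generated $\CC$-module over any field. For large $d$:
\begin{enumerate}
\item $\dim M_d$ is a fixed polynomial in finitely many of the numbers $n_i(d)$ and $q_i^{n_i(d)}$.
\item If every $q_i$ is invertible in $k$, then $\chi_M$ agrees on $G_d$ with a fixed character polynomial.
\item If $\CC$ has an initial object, then in every characteristic $\chi_M$ agrees on $G_d$ with a fixed polynomial in the functions $\binom X\mu$ and $\tau_{i,j}$.
\end{enumerate}
\end{thmx}

\begin{remark}
The module $V\mapsto V$ shows that the $\tau_{i,j}$ are needed. Without an initial object $G_d$ can act semilinearly. Theorem \ref{B} still applies then, but we do not give an explicit formula in defining characteristic. We also do not bound the stable range.
\end{remark}

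\subsection{Application 1: The exact scope of the Noetherian property}
\begin{thmx}[\textbf{Noetherian criterion}]\label{D}
Let $\CC$ be of $\FI$ type and $k$ a nonzero left Noetherian ring. All finitely generated $\CC$-modules over $k$ are Noetherian if and only if $\CC$ has finitely many atoms.
\end{thmx}

This extends \cite[Theorem 5.1]{Ga} from $\mathbb C$ to all Noetherian rings. It also corrects that theorem, which is stated with no condition on atoms and fails for finite sets colored by $\mathbb N$. (The last step of its proof omits the objects incomparable with $e_0$.) We do not use it.

\subsection{Application 2: The artinian conjectures}
Let $A$ be a finite ring. A \emph{generic representation} is a functor from free left $A$-modules of finite rank to $k$-vector spaces. For $A=k=\F_q$ these form a category $\cF$, which is locally Noetherian by \cite{PS,SS}. This was the artinian conjecture of Lannes and Schwartz. Its stronger forms, due to Powell and Djament, predict the Krull filtration $\cK_0\subset\cK_1\subset\cdots$ of $\cF$. Cases in low rank over $\F_2$ and weak forms were proved in \cite{Po1,Po2,Dj2,Dj3}.

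Let $\cF_{\Gr}$ be the category of functors on pairs $W\subset V$, a morphism of pairs being a linear map with $f(W)=W'$. Let $\cF_{\Gr,n}$ consist of those that vanish unless $\dim W=n$, and put $(\omega_nX)(V)=\bigoplus_WX(V,W)$.

\begin{thmx}[\textbf{The Krull filtration of generic representations}]\label{E}
Let $A$ be a finite ring, $k$ a field, and $F\ne0$ a finitely generated generic representation.
\begin{enumerate}
\item For $m\gg0$ we have $\dim F(A^m)=\sum_Bp_B(m)|B|^m$, where $B$ runs over finitely many finite right $A$-modules and $p_B\in\mathbb Q[t]$.
\item Suppose $|A|$ is a power of $\operatorname{char}k$. For a finite right module $B$, the Krull dimension of $k[B\otimes_A-]$ is the length of $B$. If moreover $A=\F_q$, then $\dim F(\F_q^m)$ is eventually a polynomial in $m$ and $q^m$, whose degree in $q^m$ is the Krull dimension of $F$.
\item If $A=k=\F_q$, then $\omega_n$ induces an equivalence from the locally finite objects of $\cF_{\Gr,n}$ to $\cK_n/\cK_{n-1}$, for every $n\ge0$.
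\end{enumerate}
\end{thmx}

Part (3) is the \emph{conjecture artinienne extr\^emement forte} of \cite{Dj1}. Part (1) is due to Djament--Gaujal \cite{DG} when $|A|$ is invertible in $k$. The main new ingredient in Theorems \ref{B}, \ref{C} and \ref{E} is Proposition \ref{prop:core}, on products of augmentation ideals.

\section{Preliminaries}
\subsection{Subobjects}
Let $\CC$ be of $\FI$ type. The subobjects of $d$ form a finite lattice $L(d)$, with meets given by pullbacks. A morphism $c\to d$ identifies $L(c)$ with a lower interval of $L(d)$. By connectedness, the least subobjects of all objects are isomorphic to one object $0$, and $\Hom(0,d)$ is a $G_0$-torsor. Every undercategory $c/\CC$ inherits the five axioms. The categories $\CC^\circ$ and $\CC$ have the same lattices and, by transitivity, the same isomorphism classes. We write $\oplus$ for the weak push-out over $0$ in $\CC^\circ$, and $\binom dc$ for the set of subobjects of $d$ isomorphic to $c$.

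\begin{lem}[\textbf{Gluing}]\label{lem:glue}
Let $x,y\in L(d)$. A morphism $x\vee y\to e$ is the same as a pair of morphisms $x\to e$, $y\to e$ that agree on $x\wedge y$ and whose images meet exactly in the image of $x\wedge y$.
\end{lem}
\begin{proof}
The map $x\amalg_{x\wedge y}y\to d$ factors through every subobject containing $x$ and $y$. So it represents $x\vee y$.
\end{proof}

We use three classical facts \cite{Bi,Ba}. A finite modular lattice whose coatoms meet in $0$ is a product of irreducible projective geometries, and two distinct atoms lie in the same factor exactly when their join contains a third atom. A finite irreducible projective geometry of rank at least $4$ is the lattice of subspaces of a finite vector space. An isomorphism between such lattices comes from a semilinear bijection, unique up to a scalar.

\begin{lem}[\textbf{The lattice of subobjects}]\label{lem:lattice}
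Each $L(d)$ is modular, and is a product of irreducible projective geometries.
\end{lem}
\begin{proof}
For modularity it suffices to show that $x\wedge z\le y\le z$ implies $(x\vee y)\wedge z=y$. This equality holds in $e=(x\vee y)\amalg_yz$. Hence the images of $x$ and $z$ in $e$ meet in the image of $x\wedge y=x\wedge z$. Gluing gives a morphism $x\vee z\to e$, so the equality holds in $d$ too.

Suppose an atom $a$ lies in every coatom of $d$. Let $a'\cong a$ and $e=d\oplus a'$. By modularity, a coatom of $e$ meets $d$ in $d$ or in a coatom of $d$, so it contains $a$. By transitivity every coatom of $e$ contains $a'$. This is false for the coatom $d$.
\end{proof}

The \emph{rank} of $d$ is the rank of $L(d)$. Put $P_c=k[\Hom(c,-)]$. An element of a module is \emph{torsion} if some morphism kills it. If $u\to e$ kills it, then by transitivity so does every $u\to d$ with $d\ge e$. The order $\le$ is directed. So the torsion elements form a submodule, and a finitely generated module is torsion exactly when it vanishes for large $d$.

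\subsection{Group algebras and polynomial functors}\label{sec:poly}
Fix a finite ring $A$ and a field $k$. Here, and in \S\ref{sec:core} and \S\ref{sec:generic}, a \emph{functor} is a generic representation with finite-dimensional values. Let $B$ be a finite right $A$-module, of length $\ell(B)$, and let $C\subset B$ be a submodule. Put
\[
R_B(V)=k[B\otimes_AV],\qquad I_C=\ker(R_B\to R_{B/C}).
\]
The algebra $R_B(V)$ is commutative, and $I_C(V)$ is the ideal generated by the elements $[h]-1$ with $h\in C\otimes V$. Thus $I_C+I_{C'}=I_{C+C'}$. We identify $B\otimes V$ with $\Hom(V^*,B)$.

For $U$ free, $R_{U^*}=k[\Hom(U,-)]$. An element $y\in F(U)$ defines a map $R_{U^*}\to F$, $[f]\mapsto f_*y$. We write $Jy$ for the image of a subfunctor $J$, and say that $J$ \emph{kills} $y$ if $Jy=0$.

A functor $T$ is \emph{polynomial} of degree $<r$ if $I_{U^*}^r$ kills $T(U)$ for all $U$. Equivalently, its $r$-th cross effect vanishes \cite{EM}. Polynomial functors are closed under subquotients and tensor products. The function $\dim T(A^m)$ is polynomial in $m$. Also $T$ has finite length, since its subfunctors are determined by their values on $A^r$. By the K\"unneth formula, the group homology $V\mapsto H_j(B\otimes V;k)$ is polynomial. Directly from the definition, if $T$ has degree $<r$, then
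\begin{equation}\label{eq:kill}
I_{\ker w}^r\ \text{ kills }\ [w]\otimes y\in(R_B\otimes T)(U)\qquad(w\colon U^*\to B,\ y\in T(U)).
\end{equation}

Below, the Serre subcategory generated by some objects consists of the objects having a finite filtration by subquotients of them.

\section{Classification}
This section proves Theorem \ref{A}. The list resembles the classification of finite independence algebras \cite{CS}, which we do not use.

\begin{proof}[Proof of Theorem \ref{A}]
For the converse, pullbacks are intersections, and weak push-outs are the push-outs of $G$-sets or of vector spaces. For transitivity in $\VI_q(D,E)$, note that a subobject $V'\subset V$ gives a decomposition
\begin{equation}\label{eq:split}
V=V'\oplus E'\oplus Z,\qquad Z\subset\ker\phi,
\end{equation}
where $\phi$ maps $E'$ isomorphically onto any prescribed complement of $\phi(V')$ in $\phi(V)$. The other axioms are clear, and all five pass to restricted products.

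Now let $\CC$ be of $\FI$ type with an initial object. For atoms $a,b$, write $a\sim b$ if $a\cong b$ or if $a\oplus b$ contains a third atom. Lemma \ref{lem:lattice}, applied to sums of three atoms, shows that this is an equivalence relation. It also shows that if $a\oplus b$ contains a third atom, then so does $a\oplus a$. For a class $i$, let $d_i$ be the join of the atoms of $d$ in that class. Atoms in the same factor of $L(d)$ are equivalent. Hence $d_i$ has only atoms of class $i$, and $d=\bigoplus d_i$. Gluing gives $\Hom(c,d)=\prod\Hom(c_i,d_i)$. We may therefore assume that there is a single class.

If some $a\oplus a$ has only two atoms, then $a$ is the only atom up to isomorphism and all the lattices are Boolean. By gluing, $d\mapsto\Hom(a,d)$ is an equivalence with $\FI_{G_a}$. Otherwise every $L(d)$ is irreducible, and we proceed in four steps.

\smallskip\noindent\emph{Step 1: coordinates.}
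Fix $z$ of rank $4$ and identify $L(z)$ with the subspace lattice of $Z=\F_q^4$. For each $c$, extend this to an identification of $L(c\oplus z)$ with the subspace lattice of some $Y_c\supset Z$. For $f\colon c\to c'$, the morphism $f\oplus1$ induces a semilinear injection $Y_c\to Y_{c'}$, unique up to a scalar, that fixes every subspace of $Z$. Normalize it to be the identity on $Z$. It is then linear and functorial in $f$. Let $\bar V(c)\subset Y_c$ be the subspace corresponding to $c$. We obtain a functor $\bar V\colon\CC\to\VI_q$ and a natural identification of $L(c)$ with the subspace lattice of $\bar V(c)$.

\smallskip\noindent\emph{Step 2: the space $E$.}
Let $E$ be the set of isomorphism classes of pairs $(a,v)$, with $a$ an atom and $0\ne v\in\bar V(a)$. Each nonzero $v\in\bar V(d)$ has a class $\phi(v)\in E$. By gluing, the rules
\[
\phi(v)+\phi(w)=\phi(v+w)\quad(v,w\text{ independent}),\qquad\lambda\phi(v)=\phi(\lambda v)\quad(\lambda\ne0)
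\]
define operations on $E$. Addition is commutative and associative, and $\F_q^\times$ acts by automorphisms. The identity $(v+w)+(-w)=v$ gives $s+t+(-1)t=s$ for all $s,t\in E$, so $E$ is a group. Put $0\cdot s=0$ and $\phi(0)=0$. Take $w$ independent of $v$ with $\phi(w)=0$. Then
\begin{equation}\label{eq:dist}
(\lambda v+w)+\mu v=(\lambda+\mu)v+w
\end{equation}
gives $\lambda s+\mu s=(\lambda+\mu)s$. So $E$ is a vector space and $\phi\colon\bar V(d)\to E$ is linear. Choosing bases and gluing atoms shows that $\bar V\colon\CC\to\VI_q(0,E)$ is full and essentially surjective.

\smallskip\noindent\emph{Step 3: the space $D$.}
Let $K(d)$ be the kernel of the action of $G_d$ on $\bar V(d)$. It restricts to all subobjects, and $K(x\oplus y)=K(x)\times K(y)$. If $c$ is a third atom of $a\oplus b$, then $a\oplus b=a\oplus c=c\oplus b$. Hence restriction $K(a)\times K(b)\to K(c)$ is bijective on each factor. It follows that all these groups are abelian, and we write them additively. In particular, the group $K(a)$ of a pair $(a,v)$ depends canonically only on its class $s\in E$. Call it $K_s$. For $g\in K(d)$ and $0\ne v\in\bar V(d)$, let $g(v)\in K_{\phi(v)}$ be the restriction of $g$ to the atom spanned by $v$.

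Let $v,w$ be independent, of classes $s,t$. The elements $g$ with $g(v-w)=0$ define an isomorphism $\rho_{s,t}\colon K_s\to K_t$, $g(v)\mapsto g(w)$. By gluing it depends only on $s$ and $t$. Using three independent vectors we get $\rho_{t,u}\rho_{s,t}=\rho_{s,u}$. So we may identify all the $K_s$ with one group $D$.

On the span of $v,w$ write $g=g'+g''$ with $g'(w)=g''(v)=0$. This shows that $g(v+w)=g(v)+g(w)$. For $\lambda\neq0$, the automorphism $g(v)\mapsto g(\lambda v)$ of $D$ does not depend on $v$, because $g(v-w)=0$ implies both $g(v)=g(w)$ and $g(\lambda v)=g(\lambda w)$. Take it as multiplication by $\lambda$. By \eqref{eq:dist} with $g(w)=0$, the group $D$ becomes a vector space. Evaluation on a basis now gives a natural isomorphism
\[
K(d)\cong\Hom(\bar V(d),D).
\]

\smallskip\noindent\emph{Step 4: the extension of $\bar V$ by $D$.}
Fix a pair $(a,v_0)$ of class $0$. Let $D(c)$ be the group of automorphisms $g$ of $c\oplus a$ that are the identity on $c$ and satisfy $\epsilon(g):=\bar V(g)v_0-v_0\in\bar V(c)$. Apply Steps 2 and 3 to $c/\CC$ and the functor $d\mapsto\bar V(d)/\bar V(c)$. They show that $D(c)$ is a vector space, in which $\lambda\neq0$ acts by $g\mapsto h^{-1}gh$ for any $h\in G_a$ that multiplies $v_0$ by $\lambda$.

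Given $f\colon c\to c'$, gluing $g$ to the identity of $c'$ defines a linear injection $f_*\colon D(c)\to D(c')$. The map $\epsilon$ is linear and natural, and its kernel is $D$. Its image is $\ker(\phi|_{\bar V(c)})$: lift the required linear map by Step 2, and correct the lift by an element of $K(c)$. For $\kappa\in K(c)$ and $\tilde\kappa=\kappa\oplus1$ we have $g^{-1}\kappa_*(g)=(g^{-1}\tilde\kappa g)\tilde\kappa^{-1}$. Evaluating this element of $K(c\oplus a)$ at $v_0$ gives
\begin{equation}\label{eq:kappa}
\kappa_*(g)=g+\kappa(\epsilon(g)).
\end{equation}

Choose a basis of $E$. For a finite subset $S$ of it, let $z_S$ be the sum of atoms representing the elements of $S$. Put $V(c)=\varinjlim_SD(c\oplus z_S)$. For large $S$, the kernel of $\phi$ on $\bar V(c\oplus z_S)$ projects isomorphically onto $\bar V(c)$. We get a natural exact sequence $0\to D\to V(c)\to\bar V(c)\to0$, and so a functor $V\colon\CC\to\VI_q(D,E)$ over $\VI_q(0,E)$.

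Both categories map fully and essentially surjectively to $\VI_q(0,E)$. In both, the lifts of a morphism with source $\bar V(c)$ form a torsor under $\Hom(\bar V(c),D)$. By \eqref{eq:kappa}, $V$ respects these actions. Hence $V$ is an equivalence.
\end{proof}

From now on we identify $\CC^\circ$ with the product, and write $V(d_i)$ for the vector space underlying a component of linear type.

\section{Noetherian property}\label{sec:noeth}
We reduce to the following result.

\begin{fact}[{\cite[\S\S4.3, 7.1, 8.3]{SS}}]
Finite products of the categories $\FI$ and $\VI_q$ are quasi-Gr\"obner. Hence their finitely generated modules over a left Noetherian ring are Noetherian.
\end{fact}

Suppose $\CC$ has finitely many atoms. Let $\BB$ be the product of one copy of $\FI$ for each factor of set type and one copy of $\VI_{q_i}$ for each factor of linear type. It maps to $\CC^\circ$ by $X\mapsto X\times G$ and $Z\mapsto D\oplus Z$, with $\phi=0$. We omit this functor from the notation.

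\begin{proof}[Proof of Theorem \ref{D}]
The submodule of $P_0$ formed by its values on objects of positive rank needs a generator at every atom. This proves necessity.

Now assume there are finitely many atoms, and let $M$ be finitely generated. By modularity, a morphism $c\to e\oplus b$ factors through $e\oplus b'$, where $b'=(c\vee e)\wedge b$ has rank at most that of $c$. So for each $e$ the $\BB$-module $b\mapsto M_{e\oplus b}$ is finitely generated, hence Noetherian. By \eqref{eq:split}, every object has the form $e\oplus b$ with $e$ in a fixed finite list. Therefore every ascending chain in $M$ stabilizes.
\end{proof}

\section{Products of augmentation ideals}\label{sec:core}
We return to the setting of \S\ref{sec:poly}. The goal is to show that $R_B/I_{C_1}\cdots I_{C_s}$ is no larger than the functors $R_{B/C_j}$, up to polynomial factors.

Since $(I+I')^{2r}\subset I^r+I'^r$ for ideals of a commutative ring, we have
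\begin{equation}\label{eq:sep}
\prod_{j=1}^sI_{C_0+C_j}^{2r}\ \subset\ I_{C_0}^r+\prod_{j=1}^sI_{C_j}^r .
\end{equation}
This gives a form of the familiar device of isolating one term of a relation by repeated differencing. Compare the simplicity theorems of \cite{Po1,Dj2}.

\begin{lem}[\textbf{Separation}]\label{lem:sep}
Suppose $y_0+\dots+y_s=0$ in $F(U)$, and $I_{C_j}^r$ kills $y_j$ for each $j$. Then $\prod_{j\ge1}I_{C_0+C_j}^{2r}$ kills $y_0$.
\end{lem}
\begin{proof}
Both summands on the right of \eqref{eq:sep} kill $y_0$.
\end{proof}

An \emph{$R_B$-module} is a functor $M$ with an action of $R_B(V)$ on $M(V)$ that is natural in $V$. Let $\cM_n(B)$ be the Serre subcategory of $R_B$-modules generated by the modules $R_{B/C}\otimes T$, with $\ell(B/C)\le n$ and $T$ polynomial. Here $R_B$ acts on the first factor, and $\cM_{-1}(B)=0$. These categories are stable under tensoring with polynomial functors, and $\cM_n(B/C)\subset\cM_n(B)$. Write $H_j(C;M)$ for the $R_B$-module $V\mapsto H_j(C\otimes V;M(V))$, given by group homology.

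\begin{prop}[\textbf{Products of augmentation ideals}]\label{prop:core}
For every $n\ge-1$ and every $B$:
\begin{enumerate}
\item[$(a_n)$] If $M\in\cM_n(B)$, then $H_j(C;M)\in\cM_n(B)$ for all $C\subset B$ and all $j$.
\item[$(b_n)$] If $\ell(B/C_j)\le n$ for $j=1,\dots,s$, then $R_B/I_{C_1}\cdots I_{C_s}\in\cM_n(B)$. Repetitions among the $C_j$ are allowed.
\end{enumerate}
\end{prop}
\begin{proof}
Both statements are trivial for $n=-1$.

\smallskip\noindent\emph{$(a_n)$ implies $(b_n)$.} Induct on $s$. Suppose $R_B/J\in\cM_n(B)$ and $\ell(B/C)\le n$. The homology sequence of $J\subset R_B$ contains
\[
H_1(C;R_B/J)\longrightarrow J/I_CJ\longrightarrow R_{B/C}.
\]
The outer terms lie in $\cM_n(B)$. Hence so do $J/I_CJ$ and $R_B/I_CJ$.

\smallskip\noindent\emph{$(a_{n-1})$ and $(b_{n-1})$ imply $(a_n)$.} Call $M$ \emph{good} if all $H_j(C;M)$ lie in $\cM_n(B)$. Good modules have the two-out-of-three property, and they include $\cM_{n-1}(B)$. The generators of $\cM_n(B)$ are good, because Shapiro's lemma gives
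\[
H_j(C;R_{B/C'}\otimes T)\cong R_{B/(C+C')}\otimes H_j(C\cap C';k)\otimes T .
\]
This isomorphism is induced by corestriction from $C\cap C'$, so it is natural and $R_B$-linear. It remains to show that every $R_B$-submodule $N\subset R_{\bar B}\otimes T$ is good, where $\bar B$ is a quotient of $B$ of length at most $n$.

Let $T'\subset T$ be generated by the coefficients $y_w$ of all the elements $\sum_w[w]\otimes y_w$ of $N$. Then $N\subset R_{\bar B}\otimes T'$, and it suffices to prove that
\begin{equation}\label{eq:claim}
(R_{\bar B}\otimes T')/N\in\cM_{n-1}(\bar B).
\end{equation}
Fix one coefficient of an element $\sum_w[w]\otimes y_w\in N(U)$. After translating, we may assume that it is $y_0$. Choose a free module $X$ and a surjection $\pi\colon X^*\to\bar B$. Push the element into $X\oplus U$ and translate by $\pi$. This gives
\[
\sum_w[(\pi,w)]\otimes y_w\in N(X\oplus U).
\]
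Let $C_w\subset X^*\oplus U^*$ be the kernel of $(\pi,w)$. Then $C_0=\ker\pi\oplus U^*$ and $C_0+C_w=\pi^{-1}(\im w)\oplus U^*$. Let $r$ exceed the degree of $T$. By \eqref{eq:kill} and Lemma \ref{lem:sep}, the ideal $\prod_{w\ne0}I_{C_0+C_w}^{2r}$ kills $[(\pi,0)]\otimes y_0$ modulo $N$.

A map $(f,g)\colon X\oplus U\to V$ sends this element to $[f_*\pi]\otimes g_*y_0$. Keep $g$ fixed and vary $f$. The ring map $R_{X^*}\to R_{\bar B}$ carries $I_{\pi^{-1}(\im w)}$ onto $I_{\im w}$. Therefore
\[
\Big(\prod_{w\ne0}I_{\im w}^{2r}\Big)(V)\otimes g_*y_0\subset N(V)\qquad\text{for every }g\colon U\to V.
\]
Finitely many coefficients generate $T'$. So $J\otimes T'\subset N$, where $J$ is a product of ideals $I_C$ with $0\ne C\subset\bar B$. By $(b_{n-1})$ we have $(R_{\bar B}/J)\otimes T'\in\cM_{n-1}(\bar B)$, and \eqref{eq:claim} follows.
\end{proof}

\section{Twisted free $\CC$-modules}
This section proves Theorem \ref{B}. Throughout, $k$ is a field and $\CC$ has finitely many atoms, so Theorem \ref{D} applies.

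Let $x\in L(d)$ and let $i$ be a factor. Consider the automorphisms of $d$ that are the identity on $x$ and on every $d_j$ with $j\ne i$. In set type, let $\Gamma_i(d/x)$ consist of all of them. In linear type, let it consist of those that act trivially on $V(d_i)/V(x_i)$. Equivalently, these are the ones that fix every subobject containing $x$ and have order dividing a power of $q_i$. So $\Gamma_i(d/x)$ does not depend on the choice of a map $0\to d$.

\begin{definition}[\textbf{Twisted free modules}]\label{def:tw}
A finitely generated module $F$ is \emph{twisted free of degree $c$} if it has a grading $F_d=\bigoplus_{w\in\binom dc}F_{d,w}$, and there is an $r\ge1$, such that:
\begin{enumerate}
\item each $f\colon u\to d$ maps $F_{u,w}$ into $F_{d,f(w)}$;
\item for $w\le x$ and $i$ of set type, $\Gamma_i(d/x)$ acts trivially on $F_{d,w}$;
\item for $w\le x$ and $i$ of linear type, $(g_1-1)\cdots(g_r-1)F_{d,w}=0$ for all $g_1,\dots,g_r\in\Gamma_i(d/x)$.
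\end{enumerate}
Its \emph{rank} is the rank of $c$. Let $\cT_n$ be the Serre subcategory generated by the finitely generated torsion modules and the twisted free modules of rank at most $n$.
\end{definition}

The modules $P_c$ are twisted free, and so are graded subquotients of twisted free modules. We need three further constructions.
\begin{itemize}
\item[(T1)] An external tensor product $\boxtimes_iF_i$ of twisted free $\CC_i$-modules is a twisted free $\CC^\circ$-module, and the ranks add. An external product with a torsion factor is torsion.
\item[(T2)] Restriction from $\CC$ to $\CC^\circ$ has the exact left adjoint $Q^!_d=\bigoplus_{\beta\colon0\to d}Q_{(d,\beta)}$. It preserves finite generation, torsion modules, and twisted free modules of a given degree. So it preserves $\cT_n$.
\item[(T3)] On $\VI_q(D,E)$, for $T$ polynomial, the module $d\mapsto(R_B\otimes T)(V(d))$ is a finite sum of twisted free modules of rank at most $\dim B$.
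\end{itemize}
For (T3), grade $[w]\otimes y$ by the subobject $D+\im w$. Elements of $\Gamma(d/x)$ have the form $1+h$, and $(1+h)(1+h')=1+h+h'$. So condition (3) follows from polynomiality. The module is finitely generated because $R_B\otimes T$ is a quotient of a finite sum of functors $R_{B'}$, and $R_{B'}(V(-))$ is generated in ranks at most $\dim B'$.

\subsection{A single factor}
Work first in $\VI_q(D,E)$. Fix an object $u$ and write $V(u)=D\oplus U$. Call a linear map $f\colon U\to V(d)$ \emph{compatible} if $\phi f=\phi|_U$, and put $\kappa(f)=f^{-1}(D)$. The morphisms $u\to d$ are the compatible maps with $\kappa(f)=0$. Thus $P_u\subset R_{U^*}(V(-))$.

Let $\iota\colon u\to u\oplus Z$ be the inclusion. For an ideal subfunctor $J\subset R_{U^*}$, let $J^\flat\subset P_u$ be generated by the subspaces $[\iota]\cdot J(Z)\subset(P_u)_{u\oplus Z}$, for all vector spaces $Z$. The next lemma transfers Proposition \ref{prop:core} from all linear maps to injective ones. The idea of replacing an increment by a difference of two generic ones comes from self-correction in property testing \cite{BLR}.

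\begin{lem}[\textbf{Generic differences suffice}]\label{lem:cubes}
Let $J=I_{W_1^\perp}\cdots I_{W_s^\perp}$ for subspaces $W_j\subset U$. Then $(J\cap P_u)/J^\flat$ is torsion. If all $\dim W_j\le n$, then $P_u/J^\flat\in\cT_n$.
\end{lem}
\begin{proof}
The second claim follows from the first, Proposition \ref{prop:core} and (T3). For the first, let $\alpha\in(J\cap P_u)_d$. Work in $V=V(d)\oplus\F_q^{(\infty)}$, with $\phi=0$ on the new summand. Only finitely many new coordinates will be used.

A \emph{cube} is an element $[f]\prod_j([h_j]-1)$, with $f$ compatible and $h_j\colon U/W_j\to\ker\phi$. Its \emph{base} is $f$, and its \emph{vertices} are the maps $f+h_S$, where $h_S=\sum_{j\in S}h_j$. It is \emph{generic} if $(h_j)\colon\bigoplus_jU/W_j\to V/(D+f(U))$ is injective. In that case
\begin{equation}\label{eq:ker}
\kappa(f+h_S)=\kappa(f)\cap\bigcap_{j\in S}W_j .
\end{equation}
A generic cube with $\kappa(f)=0$ lies in $J^\flat$; take $Z=\bigoplus_jU/W_j$. Call maps $g_j\colon U/W_j\to\ker\phi$ \emph{fresh} if they are injections into disjoint sets of unused coordinates.

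Translate $\alpha$ by the negative of a compatible map, and apply a linear retraction of $V$ onto $\ker\phi$. This fixes the translate and preserves $J$. It follows that $\alpha$ is a combination of cubes. Next, use the identity
\[
[h_j]-1=([g_j]-1)-[h_j]([g_j-h_j]-1)
\]
with fresh $g_j$. It writes any cube as a signed sum of generic cubes based at its vertices. So $\alpha$ is a combination of generic cubes.

Suppose $K\ne0$ is maximal among the spaces $\kappa(f)$ of their bases. Let $\Sigma=\{j:K\not\subset W_j\}$, and choose fresh $g_j$ for $j\in\Sigma$. In each cube with $\kappa(f)=K$, replace $h_j$ by $g_j$ for $j\in\Sigma$, one index at a time. Each replacement changes the cube by
\[
[f+g_j]([h_j-g_j]-1)\prod_{l\ne j}([h_l]-1).
\]
By \eqref{eq:ker}, every vertex of this cube has $\kappa\subset K\cap W_j\subsetneq K$. So it is a sum of generic cubes whose bases have $\kappa\subsetneq K$. Up to such terms, the cubes with $\kappa(f)=K$ add up to $\beta\prod_{j\in\Sigma}([g_j]-1)$, where $\beta$ is a combination of maps with $\kappa=K$.

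By \eqref{eq:ker} and maximality, the part of $\alpha$ supported on maps with $\kappa=K$ is $\pm\beta$. Since $\alpha\in P_u$, we get $\beta=0$. We have eliminated $K$ and introduced only proper subspaces of it. After finitely many steps every base has $\kappa=0$.
\end{proof}

Now let the factor be of either type. Fix $r\ge1$ and $w\in L(u)$. In linear type, write $V(w)=D\oplus W$ with $W\subset U$ and put $\fa(w)=(I_{W^\perp}^r)^\flat$. In set type, put $\fa(w)=\ker(P_u\to P_w)$. In both types put
\[
\fc(w)=\bigcap_{x\not\ge w}\fa(x),\qquad\fb(w)=\fa(w)+\fc(w).
\]

\begin{lem}\label{lem:one}
If $w$ has rank $n$, then $P_u/\fa(w)\in\cT_n$ and $P_u/\fb(w)\in\cT_{n-1}$.
\end{lem}
\begin{proof}
In linear type, \eqref{eq:sep} shows that $\fb(w)$ contains $\big(\prod_{X\not\supset W}I_{(W\cap X)^\perp}^{2r}\big)^\flat$. Both claims then follow from Lemma \ref{lem:cubes}.

In set type, $P_u/\fa(w)$ embeds in $P_w$. For the second claim, let $\alpha\in(P_u)_d$ lie in the kernel of $P_u\to\bigoplus_oP_{w\setminus o}$, where $o$ runs over the orbits of $w$. It suffices to show that the image of $\alpha$ at $d\oplus w$ lies in $\fb(w)$. For a set $S$ of orbits of $w$, form $\alpha_S$ by redefining each map in $\alpha$, on the orbits in $S$, to be the inclusion into the new summand. If $S\ne\varnothing$, then $\alpha_S\in\fa(w)$ by the assumption on $\alpha$. The sum $\sum_S(-1)^{|S|}\alpha_S$ restricts to zero on any $x$ that misses an orbit of $w$, so it lies in $\fc(w)$. Hence $\alpha_\varnothing\in\fb(w)$.
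\end{proof}

\subsection{Submodules of twisted free modules}
\begin{prop}[\textbf{Submodules are nearly graded}]\label{prop:key}
Let $F$ be twisted free of rank $n$, let $N\subset F$ be a submodule, and let $\tilde N$ be the graded submodule spanned by the homogeneous components of the elements of $N$. Then $\tilde N/N\in\cT_{n-1}$.
\end{prop}
\begin{proof}
The module $\tilde N$ is finitely generated. So it suffices to show that one component $y_w$ of an element $\sum_xy_x\in N_u$ generates a submodule of $F/N$ lying in $\cT_{n-1}$.

Regard $u$ as an object of $\CC^\circ$. It represents the module $P=\boxtimes_iP_{u_i}$. For $\fa\subset P_{u_i}$, let $\fa^{(i)}\subset P$ be obtained by putting $\fa$ in the $i$-th position. Take $r$ as in Definition \ref{def:tw}. Then $\fa(x_i)^{(i)}$ kills $y_x$. In set type this follows from transitivity and condition (2). In linear type it follows from condition (3), because the maps $1+h$, with $h\colon V(u_i)/V(x_i)\to Z$, belong to $\Gamma_i\big((u\oplus Z)/(x\oplus Z)\big)$.

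If $x\ne w$, then $x_i\not\ge w_i$ for some $i$. So $\boxtimes_i\fc(w_i)$ kills every $y_x$ with $x\ne w$, and hence it kills $y_w$ modulo $N$. Thus the map from $P$ to $F/N$ given by $y_w$ factors through
\[
Q=P\Big/\Big(\sum_i\fa(w_i)^{(i)}+\boxtimes_i\fb(w_i)\Big)\ \hookrightarrow\ \bigoplus_i\Big(P_{u_i}/\fb(w_i)\Big)\boxtimes\Big(\boxtimes_{j\ne i}P_{u_j}/\fa(w_j)\Big).
\]
By Lemma \ref{lem:one} and (T1), $Q\in\cT_{n-1}$. The $\CC$-submodule generated by $y_w$ is a quotient of $Q^!$, which lies in $\cT_{n-1}$ by (T2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The class contains $\cT_{-1}$. Suppose it contains $\cT_{n-1}$. In Proposition \ref{prop:key} it then contains $\tilde N$ and $\tilde N/N$, hence $N$. So it contains all subquotients of twisted free modules of rank $n$, and therefore all of $\cT_n$. A module finitely generated in ranks at most $n$ lies in $\cT_n$.
\end{proof}

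\section{Character polynomials}
It remains to compute the characters of twisted free modules. We may take $k$ algebraically closed. Let $\BB$ be as in \S\ref{sec:noeth}, and let $Z=(Z_i)$ be the tuple of linear components of $b\in\BB$. It is a module over $A=\prod\F_{q_i}$. Polynomial functors of $Z$ are defined as in \S\ref{sec:poly}, using all linear maps. Their dimensions are polynomial in the numbers $\dim Z_i$.

\begin{lem}[\textbf{Degree zero}]\label{lem:zero}
Let $\Theta$ be a twisted free $\BB$-module of degree $0$. For large $b$ it agrees with a polynomial functor of $Z$, and its character is a fixed polynomial in the $\tau_{i,j}$.
\end{lem}
\begin{proof}
The module $\Theta$ is a quotient of a finite sum of modules $\boxtimes_iP_{u_i}/\fa(0)$. A factor of set type embeds in the constant module. By Lemma \ref{lem:cubes}, a factor of linear type embeds in $R_{U^*}/I_{U^*}^r$ modulo torsion. So, modulo torsion, $\Theta=S'/S''$ for $\BB$-submodules $S''\subset S'$ of a polynomial functor $\Pi$.

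For a $\BB$-submodule $S\subset\Pi$, let $\bar S(Z)$ consist of the elements that some morphism of $\BB$ carries into $S$. This does not depend on the set components of $b$. It equals $S_b$ for large $b$, by Theorem \ref{D}. We claim that $\bar S$ is stable under every linear map $f\colon Z\to Z'$. Let $t$ exceed the degree of $\Pi$, and let $h_1,\dots,h_t$ be the inclusions of $Z$ in $Z'\oplus Z^t$. There
\[
f_*y=-\sum_{\Sigma\ne\varnothing}(-1)^{|\Sigma|}(f+h_\Sigma)_*y,
\]
and each $f+h_\Sigma$ is injective. This proves the claim. So $\Theta$ eventually agrees with the polynomial functor $T=\bar S'/\bar S''$.

For the character we use the standard induction on the degree $t$ of $T$; compare \cite{Pi}. Degree zero is clear. Let $L$ be the $t$-th cross effect of $T$. The natural map $L(Z,\dots,Z)_{S_t}\to T(Z)$ is bijective on $t$-th cross effects, so its kernel and cokernel have smaller degree. Since $L$ is additive in each variable, the source equals
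\[
\Big(L(A,\dots,A)\otimes_{(k\otimes_{\mathbb Z}A)^{\otimes t}}(k\otimes_{\mathbb Z}Z)^{\otimes t}\Big)_{S_t}.
\]
This is a strict polynomial functor of the spaces $k\otimes_\sigma Z_i$, where $\sigma$ runs over the embeddings $\F_{q_i}\to k$. A $p$-regular element is diagonalizable on these spaces. By the weight decomposition, its Brauer character is a fixed symmetric function of the lifted eigenvalues on each space. So it is a polynomial in their power sums, which are among the $\tau_{i,j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
\emph{Reduction to finitely many atoms.} Write $M=P/N$ with $P=\bigoplus_lP_{c_l}$ a finite sum. Let $\CC'$ be the full subcategory obtained by keeping only the factors that occur in the $c_l$, and replacing each $E_i$ by the span of the images of the $c_l$. It is of $\FI$ type with finitely many atoms. Each $d$ has a largest subobject $d'$ in $\CC'$, and $P_d=P_{d'}$.

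Let $\bar N\subset P$ be the preimage of the torsion of $M$. Then $\bar N_d=\bar N_{d'}$, so $\bar N$ is finitely generated by Theorem \ref{D} for $\CC'$. Hence $M_d=(P/\bar N)_{d'}$ for large $d$. The functions $n_i$, $\tau_{i,j}$ and $\binom X\mu$ belonging to $\CC'$ take the same values on $d$ and on $d'$. We may thus replace $\CC$ by $\CC'$.

The three conclusions have the two-out-of-three property. By Theorem \ref{B}, we may assume that $M=F$ is twisted free of degree $c$. Its torsion submodule is graded, so we may also assume that $F$ is torsion-free. The representation $F_d$ is induced from the representation $F_{d,w}$ of the stabilizer of $w$.

\smallskip\noindent\emph{Part (2).} Call a factor \emph{tame} if it has set type or if $q_i$ is invertible in $k$. In a tame linear factor the ideals $I_{W^\perp}$ are idempotent. By Lemma \ref{lem:cubes}, $\fa(w)$ then equals $\ker(P_u\to P_w)$ up to torsion. As $\fa(w_i)^{(i)}$ kills $F_{u,w}$, we obtain:
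\begin{quote}
$(*)$ Two morphisms $u\to d$ that agree on $w$, and differ only in tame factors, induce the same map on $F_{u,w}$.
\end{quote}
If all factors are tame, the stabilizer of $w$ therefore acts on $F_{d,w}$ through its quotient $G_c$, and the transition maps between these spaces are $G_c$-equivariant. They are injective. By $(*)$ and finite generation, they are surjective for large $d$. So for one representation $\theta$ we have $F_d\cong\Ind_c(\theta)_d$ for all large $d$. Its character is $\sum_\mu\chi_\theta(\mu)\binom X\mu$, as in \cite[\S3]{Ga}, with $\mu$ running over the $p$-regular classes if $p>0$.

\smallskip\noindent\emph{Part (1).} By \eqref{eq:split} there is a fixed $e$ such that, for large $d$, every morphism $c\to d$ is isomorphic to an inclusion $c\to c\oplus e\oplus b$ with $b\in\BB$. Here $\phi$ identifies $V(e_i)/D_i$ with a complement $E_i'$ of $\phi(V(c_i))$ in $E_i$, and the set components of $e$ are empty. The $\BB$-module $\Theta_b=F_{c\oplus e\oplus b,\,c}$ is finitely generated by \S\ref{sec:noeth}, and is twisted free of degree $0$. By Lemma \ref{lem:zero}, its dimension is eventually polynomial in the $n_i(d)$.

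We multiply this by $|\binom dc|$, which is a constant times $\prod_i|\Hom(c_i,d_i)|$. In set type, $|\Hom(c_i,d_i)|$ is polynomial in $n_i(d)$. In linear type, for $d\ge c$, it is a constant times
\[
q_i^{\,n_i(d)\dim\phi(V(c_i))}\prod_{0\le j<n_i(c)}\big(q_i^{n_i(d)}-q_i^j\big).
\]

\smallskip\noindent\emph{Part (3).} Let $g\in G_d$ be $p$-regular and stabilize $w\cong c$, with restriction $\psi\in G_c$. In each factor that is not tame, Maschke's theorem lets us choose \eqref{eq:split} to be $g$-stable. Then $g$ is trivial on $E_i'$, since it preserves $\phi$. In the tame factors, $(*)$ lets us replace $g$ by $\psi\oplus1$. So $g$ acts on $F_{d,w}=\Theta_b$ as $\psi\oplus1\oplus g'$, where $\tau_{i,j}(g')=\tau_{i,j}(g)-\tau_{i,j}(\psi)$.

Apply Lemma \ref{lem:zero} to the eigenspaces of $\psi$ on $\Theta$. It shows that the character of $g$ on $F_{d,w}$ is a polynomial $\Phi_\mu$ in the $\tau_{i,j}(g)$, depending only on the class $\mu$ of $\psi$. Summing over the $g$-stable $w$ gives $\chi_F=\sum_\mu\binom X\mu\Phi_\mu$.
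\end{proof}

\section{Example: Generic representations}\label{sec:generic}
We finish by applying Proposition \ref{prop:core} to functors, in the notation of \S\ref{sec:poly}. The following objects play the role of twisted free modules. Over a finite field they are Djament's functors $\omega_nX$, with $C=W^\perp$.

\begin{definition}[\textbf{Standard functors}]
A functor $G$ is \emph{$n$-graded} if $G(U)=\bigoplus_CG(U)_C$, where $C\subset U^*$ runs over the submodules of colength $n$, and if each $f\colon U\to V$ acts as follows. It maps $G(U)_C$ into $G(V)_{(f^*)^{-1}C}$ when $V^*\to U^*/C$ is onto, and to zero otherwise. It is \emph{standard of level $n$} if moreover it is finitely generated and, for some $r$, the ideal $I_C^r$ kills $G(U)_C$ for all $U$ and $C$.

Let $\cS_n$ be the Serre subcategory generated by the standard functors of level at most $n$.
\end{definition}

Filter $R_B\otimes T$ by the length of $\im w$, and grade the quotients by $\ker w$. They are standard by \eqref{eq:kill}. So $R_B\otimes T\in\cS_{\ell(B)}$. In particular, objects of $\cM_n(B)$ lie in $\cS_n$, and every finitely generated functor lies in some $\cS_n$.

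\begin{lem}\label{lem:std}
Let $G$ be standard of level $n$.
\begin{enumerate}
\item The lattice of graded subfunctors of $G$ has finite length. In particular they are all standard.
\item For $m\gg0$, $\dim G(A^m)=\sum_Bp_B(m)\,|\mathrm{Surj}(A^m,B)|$, with $\ell(B)=n$ and $p_B\in\mathbb Q[t]$.
\item If $\tilde N$ is the smallest graded subfunctor containing $N\subset G$, then $\tilde N/N\in\cS_{n-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
For each of the finitely many $B$ of length $n$, fix a surjection $\pi\colon X^*\to B$ with $X$ free. Put $G^B(V)=G(X\oplus V)_{\ker\pi\oplus V^*}$. This functor of $V$ is polynomial, since $V^*$ lies in the grading submodule. Two surjections from a free module onto $B$ differ by an automorphism, by projective covers and Krull--Schmidt. This gives (2). Since $U\to X\oplus U$ is split injective, it also shows that a graded subfunctor $N$ is determined by the subfunctors $N^B\subset G^B$. This gives (1).

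For (3), $\tilde N$ is generated by finitely many components $y_{C_0}$ of elements $\sum_Cy_C\in N(U)$. By Lemma \ref{lem:sep}, the ideal $J=\prod_{C\ne C_0}I_{C_0+C}^{2r}$ kills $y_{C_0}$ modulo $N$. Each $C_0+C$ has colength less than $n$. So $R_{U^*}/J\in\cS_{n-1}$ by Proposition \ref{prop:core}.
\end{proof}

Exactly as in the proof of Theorem \ref{B}, we conclude:
\begin{quote}
$(**)$ A class with the two-out-of-three property that contains the standard functors of level at most $n$ contains $\cS_n$.
\end{quote}

Recall that $\Kdim0=-1$, and that $\Kdim F\le n$ if in every descending chain of subobjects almost all successive quotients have $\Kdim\le n-1$. The Krull dimension of an extension is the maximum of those of its two ends.

Suppose now that $|A|$ is a power of $\operatorname{char}k$. For a finitely generated graded functor $G$, let $G_t$ be the sum of all $I_C^ty$ with $y\in G(U)_C$. This is a graded subfunctor, and $G/G_t$ is standard. It suffices to let $y$ run over finitely many homogeneous generators, since precomposition with $f$ is a ring map carrying $I_{(f^*)^{-1}C}$ into $I_C$. Augmentation ideals of finite $p$-groups are nilpotent in characteristic $p$. Hence
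\begin{equation}\label{eq:inter}
\bigcap_tG_t=0.
\end{equation}

\begin{prop}[\textbf{Krull dimension}]\label{prop:krull}
Suppose $|A|$ is a power of $\operatorname{char}k$. Every nonzero subfunctor $N$ of a standard functor $G$ of level $n$ has $\Kdim N=n$. Every $F\in\cS_n\setminus\cS_{n-1}$ has such an $N$ as a subquotient, and $\Kdim F=n$.
\end{prop}
\begin{proof}
Induct on $n$. In a descending chain $N_t\subset G$, the $\tilde N_t$ stabilize by Lemma \ref{lem:std}(1). From then on $N_t/N_{t+1}\subset\tilde N_{t+1}/N_{t+1}\in\cS_{n-1}$. So all objects of $\cS_n$ have $\Kdim\le n$.

For the lower bound let $n\ge1$. Put $G^+(U)=\bigoplus_{C\subset C'}G(U)_C$, where $C$ has colength $n$ and $C'$ has colength $n-1$. Maps act as in $G$, and on the pairs $(C,C')$ by preimage. Then $G^+$ is finitely generated and $(n-1)$-graded by $C'$. The diagonal $\nu\colon G\to G^+$ is a natural injection. Let $N_t=N\cap\nu^{-1}(G_t^+)$. These have zero intersection by \eqref{eq:inter}.

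We claim that $N_t\ne0$ for all $t\ge r$. Take $y=\sum_Cy_C\in N(U)$ with $y_{C_0}\ne0$. Let $h_1,\dots,h_s$ list each element of $U^*\setminus C_0$ exactly $t$ times. View $h_j$ as a map to the $j$-th new coordinate of $U\oplus A^s$, and put $\delta=[\iota]\prod_j([h_j]-1)$, with $\iota$ the inclusion of $U$. Then $\delta\in I_C^t$ for every submodule $C\not\subset C_0$. So $\delta y=\delta y_{C_0}$, and this element lies in $N_t$. Its component in degree $C_0\oplus(A^s)^*$ is $\pm\iota_*y_{C_0}\ne0$. This proves the claim.

Hence infinitely many $N_t/N_{t+1}$ are nonzero. Each embeds in the standard functor $G^+/G_{t+1}^+$ of level $n-1$, so it has Krull dimension $n-1$. Thus $\Kdim N=n$.

Finally, $F\in\cS_n\setminus\cS_{n-1}$ has a subquotient $N'/N''\notin\cS_{n-1}$, with $N''\subset N'$ inside a standard $G$ of level $n$. By Lemma \ref{lem:std}(3), $N'\not\subset\tilde N''$. The image of $N'$ in $G/\tilde N''$ is the required $N$.
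\end{proof}

The last input is Djament's vanishing theorem. Objects of $\cF$ may have infinite-dimensional values.

\begin{fact}[{\cite[Introduction, Corollaire 7]{Dj1}}]\label{fact:dj}
Let $X\in\cF_{\Gr,j}$ be locally finite and let $Y\in\cF_{\Gr,n}$. If $j<n$, then $\Ext^*_\cF(\omega_jX,\omega_nY)=0$. If $j=n$, then $\omega_n$ induces an isomorphism $\Ext^*_{\cF_{\Gr,n}}(X,Y)\cong\Ext^*_\cF(\omega_nX,\omega_nY)$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{E}]
By M\"obius inversion, $|\mathrm{Surj}(A^m,B)|$ is a fixed linear combination of the $|B'|^m$ with $B'\subset B$. So (1) follows from Lemma \ref{lem:std}(2) and $(**)$.

For (2), $R_B$ lies in $\cS_{\ell(B)}$ and has a nonzero standard quotient of level $\ell(B)$. Proposition \ref{prop:krull} gives its Krull dimension. If $A=\F_q$, the dimension of an object of $\cS_n$ has degree at most $n$ in $q^m$, by $(**)$. A nonzero standard functor of level $n$ has degree exactly $n$. So does each of its nonzero subfunctors, by Lemma \ref{lem:std}(3). Now apply Proposition \ref{prop:krull} again.

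For (3), $\cF$ is locally Noetherian, and a Noetherian object lies in $\cK_n$ exactly when its Krull dimension is at most $n$ \cite{GR}. So the finitely generated objects of $\cK_n$ form $\cS_n$. The standard functors of level $n$ are the $\omega_nX$ with $X$ of finite length, by Lemma \ref{lem:std}(1) and \eqref{eq:inter}. In particular $\omega_n$ sends locally finite objects into $\cK_n$.

By Fact \ref{fact:dj} and $(**)$, we have $\Ext^*_\cF(F,\omega_nY)=0$ for all $F\in\cS_{n-1}$. An object with this vanishing property has no nonzero subobject in $\cK_{n-1}$. Neither does its injective hull, and so the cokernel again has the vanishing property. Thus $\omega_nY$ has a resolution by injectives with no nonzero subobject in $\cK_{n-1}$. Such injectives remain injective in $\cF/\cK_{n-1}$, and maps into them are unchanged \cite[Ch.~III]{Gab}. Hence, for $X$ locally finite,
\[
\Ext^*_{\cF/\cK_{n-1}}(\omega_nX,\omega_nY)\cong\Ext^*_\cF(\omega_nX,\omega_nY)\cong\Ext^*_{\cF_{\Gr,n}}(X,Y).
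\]
So the induced functor is fully faithful, and the images of the objects of finite length are closed under extensions. By Lemma \ref{lem:std}(3), a subquotient $N'/N''$ of a standard functor of level $n$ becomes isomorphic to the standard functor $\tilde N'/\tilde N''$ modulo $\cK_{n-1}$. The essential image therefore contains $\cS_n$. The functor commutes with filtered colimits, so its essential image is all of $\cK_n/\cK_{n-1}$.
\end{proof}

\begin{thebibliography}{CEFN}
\bibitem[Ba]{Ba} R. Baer, \emph{Linear Algebra and Projective Geometry}, Academic Press, 1952.
\bibitem[Bi]{Bi} G. Birkhoff, \emph{Lattice Theory}, 3rd ed., Amer. Math. Soc., 1967.
\bibitem[BLR]{BLR} M. Blum, M. Luby, R. Rubinfeld, Self-testing/correcting with applications to numerical problems, \emph{J. Comput. System Sci.} 47 (1993).
\bibitem[CS]{CS} P. Cameron, C. Szab\'o, Independence algebras, \emph{J. London Math. Soc.} 61 (2000).
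\bibitem[CEF]{CEF} T. Church, J. Ellenberg, B. Farb, FI-modules and stability for representations of symmetric groups, \emph{Duke Math. J.} 164 (2015).
\bibitem[CEFN]{CEFN} T. Church, J. Ellenberg, B. Farb, R. Nagpal, FI-modules over Noetherian rings, \emph{Geom. Topol.} 18 (2014).
\bibitem[Dj1]{Dj1} A. Djament, Cat\'egories de foncteurs en grassmanniennes, arXiv:math/0610598; see also \emph{M\'em. Soc. Math. Fr.} 111 (2007).
\bibitem[Dj2]{Dj2} A. Djament, Cat\'egories de foncteurs en grassmanniennes et filtration de Krull, arXiv:math/0611861.
\bibitem[Dj3]{Dj3} A. Djament, Le foncteur $V\mapsto\F_2[V]^{\otimes3}$ entre $\F_2$-espaces vectoriels est noeth\'erien, \emph{Ann. Inst. Fourier} 59 (2009).
\bibitem[DG]{DG} A. Djament, T. Gaujal, Repr\'esentations g\'en\'eriques des groupes lin\'eaires finis en in\'egale caract\'eristique, arXiv:2305.02581.
\bibitem[EM]{EM} S. Eilenberg, S. Mac Lane, On the groups $H(\Pi,n)$, II, \emph{Ann. of Math.} 60 (1954).
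\bibitem[Gab]{Gab} P. Gabriel, Des cat\'egories ab\'eliennes, \emph{Bull. Soc. Math. France} 90 (1962).
\bibitem[Ga]{Ga} N. Gadish, Categories of FI type: a unified approach to generalizing representation stability and character polynomials, \emph{J. Algebra} 480 (2017). References are to arXiv:1608.02664.
\bibitem[GT]{GT} W. L. Gan, K. Ta, Bounding regularity of $\VI^m$-modules, arXiv:2512.25010.
\bibitem[GW]{GW} W. L. Gan, J. Watterlond, A representation stability theorem for VI-modules, \emph{Algebr. Represent. Theory} 21 (2018).
\bibitem[GR]{GR} R. Gordon, J. C. Robson, The Gabriel dimension of a module, \emph{J. Algebra} 29 (1974).
\bibitem[Ha]{Ha} N. Harman, Virtual Specht stability for FI-modules in positive characteristic, \emph{J. Algebra} 488 (2017).
\bibitem[LY]{LY} L. Li, N. Yu, $\FI^m$-modules over Noetherian rings, \emph{J. Pure Appl. Algebra} 223 (2019).
\bibitem[Na1]{Na1} R. Nagpal, FI-modules and the cohomology of modular representations of symmetric groups, arXiv:1505.04294.
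\bibitem[Na2]{Na2} R. Nagpal, VI-modules in nondescribing characteristic, part I, \emph{Algebra Number Theory} 13 (2019).
\bibitem[Pi]{Pi} T. Pirashvili, Polynomial functors, \emph{Trudy Tbiliss. Mat. Inst.} 91 (1988).
\bibitem[Po1]{Po1} G. Powell, The structure of indecomposable injectives in generic representation theory, \emph{Trans. Amer. Math. Soc.} 350 (1998).
\bibitem[Po2]{Po2} G. Powell, The Artinian conjecture for $I^{\otimes2}$, \emph{J. Pure Appl. Algebra} 128 (1998).
\bibitem[PS]{PS} A. Putman, S. Sam, Representation stability and finite linear groups, \emph{Duke Math. J.} 166 (2017).
\bibitem[SS]{SS} S. Sam, A. Snowden, Gr\"obner methods for representations of combinatorial categories, \emph{J. Amer. Math. Soc.} 30 (2017).
\end{thebibliography}

\end{document}
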